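\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\proj}{\mathbb P}
\newcommand{\ddc}{dd^c}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Av}{\overline{\mathrm{Av}}}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Q}{\mathcal Q}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\begin{document}
\title[Robust expansion along the Green current]{Robust non-uniform expansion along the Green current for holomorphic endomorphisms of $\proj^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

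\begin{abstract}
We construct open sets of holomorphic endomorphisms of $\proj^2(\C)$ for which the trace measure of the Green current is equivalent to an exact invariant probability measure with two positive Lyapunov exponents. For these maps the basins of saddle measures are negligible, and almost no point of the Julia set lies on a Fatou disk. This gives a negative answer to a question of Daurat on an open set of maps, and a holomorphic counterpart of Viana's robust non-uniformly expanding maps with critical points.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a holomorphic endomorphism of $\proj^2=\proj^2(\C)$ of degree $d\ge2$, with Green current $T$. It has two Julia sets: $J_1=\supp(T)$, and the support $J_2$ of the equilibrium measure $\mu_{eq}=T\wedge T$. The reference measure on $J_1$ is the trace $\sigma_T=T\wedge\omega$, where $\omega$ is the Fubini--Study form. Like the volume in real dynamics, it is not invariant but its null sets are. A basic problem is to describe the orbit of $\sigma_T$-almost every point.

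The known answers that are stable under perturbation involve contraction. Bedford and Jonsson \cite{BJ} treated the basin of the line at infinity of a regular polynomial map. Daurat \cite{Da} treated the basins of a large class of attracting sets; see also \cite{Taf}. In these basins $T$ is laminated by stable manifolds, and $\sigma_T$-almost every orbit is equidistributed with respect to a saddle measure of entropy $\log d$. Daurat asked whether $\sigma_T$-almost every point always lies in the basin of a saddle measure \cite[\S8.2]{Da}.

There are exceptions. Dujardin \cite{Du2} found skew products whose Green current is not laminar outside $J_2$. For Latt\`es maps, and for some symmetric products, all directions are expanded $\sigma_T$-almost everywhere. But these maps preserve a pencil or a web, and such a structure disappears under perturbation. Indeed every curve meets $J_1$, so expansion in all directions has to coexist with critical points. For rational maps of $\proj^1$, expansion almost everywhere occurs on a set of parameters of positive measure \cite{Re}, but it is not expected on any open set.

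We show that it does occur on open sets in dimension two.

\begin{theorem}\label{th main}
Let $0<\varepsilon<1/2$. For infinitely many $d$ there is a non-empty open set $\U$ of endomorphisms of $\proj^2$ of degree $d$ such that every $f\in\U$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $J_1=J_2$. In particular, the critical curve meets $J_2$.
\item There is a unique invariant probability measure $\nu\ll\sigma_T$. It is equivalent to $\sigma_T$ and exact. Hence $f^n_*\sigma_T\to\nu$ in total variation, and
$\frac1n\sum_{i<n}\delta_{f^i(x)}\rightharpoonup\nu$ for $\sigma_T$-almost every $x$.
\item The Lyapunov exponents and the entropy of $\nu$ satisfy
$$\chi_1\ge\chi_2\ge\left(\tfrac12-\varepsilon\right)\log d,\qquad h_\nu(f)=\log d+2\chi_2 .$$
\end{enumerate}
\end{theorem}

A \emph{Fatou disk} is a non-constant holomorphic disk along which the iterates of $f$ form a normal family.

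\begin{coro}\label{coro}
For $f\in\U$, the union of the basins of all saddle measures is $\sigma_T$-negligible, and so is the union of all Fatou disks. In particular, no non-zero part of $T$ is laminated by stable manifolds.
\end{coro}

The core of Theorem \ref{th main} is an estimate that holds along every holomorphic disk. Put
$$\Psi_f(x)=\log\|Df(x)^{-1}\|\in(-\infty,+\infty].$$

\begin{theorem}\label{th disks}
The set $\U$ can be chosen so that the following holds. Let $f\in\U$, and let $\varphi:\D\to\proj^2$ be holomorphic, with image in none of the curves $f^{-n}(\Crit f)$, $n\ge0$. Then for $\varphi^*T$-almost every $t$,
$$\liminf_{n\to\infty}\frac1n\sum_{i<n}\Psi_f(f^i(\varphi(t)))\le-\left(\tfrac12-\varepsilon\right)\log d .$$
\end{theorem}

The study of the derivative at $\sigma_T$-typical points was started by Dujardin \cite{Du1}. He showed that the exponent along $T$ is at most $\frac12\log d$, and is non-positive outside $J_2$. So the constant $\frac12$ in (c) is optimal. The special case $\mu_{eq}\ll\sigma_T$ is studied in \cite{Du1,DT,Tap}. In real dynamics, open sets of non-uniformly expanding maps with critical points were discovered by Viana \cite{V}, and their absolutely continuous measures were built by Alves \cite{A}; see also \cite{Ts}. Those maps are partially hyperbolic, and one iterates curves tangent to an invariant cone field. We have no cone field. The iterates of a disk may have cusps, and may be tangent to the critical curve to high order.

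Our maps are the perturbations of $f_N=h\circ g^N$, where $g$ is a Latt\`es map, $h$ is a fixed endomorphism and $N$ is large. Each iteration gains $N\log2$ in the logarithm of the derivative. The difficulty is to bound the loss near the critical curve, since rare and very close approaches could cancel any gain. Two facts are used. First, a disk that stays near a curve of genus at least two carries little Green mass, by Brody's lemma. Second, the slices of $T$ satisfy a three-disk inequality, which prevents much mass from accumulating just outside such a disk. Together they limit how closely a disk can follow the curve. We deduce that the mean loss is $O(\sqrt N)$.

Section \ref{s prel} collects standard facts, and Section \ref{s maps} defines the maps. The recurrence estimate is proved in Section \ref{s rec}. Theorems \ref{th disks} and \ref{th main} are proved in Sections \ref{s disks} and \ref{s main}. Section \ref{s rmk} lists what remains open.

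\section{Preliminaries}\label{s prel}

\subsection{The Green current}
We normalize $\omega$ to have mass one, and $\ddc\log|t|=\delta_0$. See \cite{DS} for the following facts. We have $T=T_f=\omega+\ddc u_f$, where $u_f$ is H\"older and $\int u_f\,\omega^2=0$. The map $f\mapsto u_f$ is continuous for the uniform norm. The measure $\sigma_T$ gives no mass to analytic sets, and it is the average of $T\wedge[L]$ over all lines $L$. Since $f^*T=dT$, we have $f^*\sigma_T=d\,T\wedge f^*\omega$. So images and preimages of $\sigma_T$-null sets are null. There is a proper algebraic set $\E$ such that $d^{-2n}f^{n*}\delta_x\to\mu_{eq}$ for all $x\notin\E$.

Let $v_f$ be the function $(3d-3)^{-1}\log\|\mathrm{Jac}\,f\|$ minus its maximum. It is $\omega$-psh and non-positive. Locally uniformly in $f$,
\begin{equation}\label{eq Psi v}
-C\le\Psi_f\le C(1+|v_f|).
\end{equation}

\subsection{Holomorphic disks}
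If $D\subset\C$ is a disk, $\lambda D$ is the concentric disk with $\lambda$ times its radius. We call a compact curve \emph{hyperbolic} if it contains no non-constant entire curve. This holds if all its components have geometric genus at least two, and it is inherited by preimages under endomorphisms.

We use Brody's lemma \cite{Br} in the following form. If $\varphi_k:\D\to\proj^2$ are holomorphic and $\|\varphi_k'(0)\|\to\infty$, then suitable affine reparametrizations of a subsequence converge to a non-constant entire curve.

\begin{lemma}\label{l small}
For every $C_0$ there is $C$ with the following property. If $\varphi:\D\to\proj^2$ is holomorphic, $|b|\le C_0$, and $\varphi^*\omega+\ddc b$ is a positive measure of mass at most $1/2$, then $\|\varphi'(0)\|\le C$.
\end{lemma}

\begin{proof}
Otherwise Brody's lemma gives a non-constant entire curve $\Phi$. Jensen's formula for the reparametrized disks gives, in the limit,
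$$\int_1^r\Phi^*\omega(D(0,s))\frac{ds}s\le\frac12\log r+2C_0 .$$
So $\Phi$ has area at most $1/2$. An entire curve of finite area is rational and has integer area, a contradiction.
\end{proof}

\begin{lemma}\label{l sh}
Let $w\le0$ be subharmonic on $D(0,6)$, with $\sup_{D(0,2)}w\ge-M$ and $M\ge1$.
\begin{enumerate}[label=(\roman*)]
\item If $\eta$ is a measure on $D(0,1)$ with $\eta(D(t,r))\le C_0r^\alpha$ for all $t,r$, where $\alpha>0$, then $\int w^2d\eta\le C(C_0,\alpha)M^2$.
\item If $|t|\le1$ and $r\le1/2$, then $\sup_{D(t,r)}w\ge-CM\log(1/r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction $\rho$ of $\ddc w$ to $D(0,4)$ has mass at most $CM$. The Riesz decomposition gives $w(t)\ge-CM+\int\log(|t-s|/8)\,d\rho(s)$ on $D(0,3)$. Minkowski's inequality gives (i), and averaging on circles gives (ii).
\end{proof}

\section{The maps and the slices of their Green currents}\label{s maps}

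\subsection{A Latt\`es map}
Let $E$ be an elliptic curve and $X=E\times E$. Let $\Gamma$ be the group of order $8$ generated by the sign changes and the exchange of the two coordinates. Then $X/\Gamma=\mathrm{Sym}^2\proj^1=\proj^2$; let $\pi:X\to\proj^2$ be the quotient map. Multiplication by $2$ descends to a classical Latt\`es map $g$ of degree $4$. The current $\pi^*T_g$ is a flat K\"ahler form $\omega_X$. In particular $T_g\ge c\,\omega$ for some $c>0$.

Consider the homomorphisms from $X$ to $E$
$$s_1=2z_1,\qquad s_2=2z_2,\qquad s_3=z_1-z_2,\qquad s_4=z_1+z_2 .$$
The group $\Gamma$ permutes them up to sign. The Jacobian of $\pi$ vanishes exactly on the curves $\{s_j=0\}$, to order one. Let $\omega_E$ be the flat form of mass one on $E$. Let $\gamma\le0$ be an even function on $E$ with $\ddc\gamma=\delta_0-\omega_E$, so that $\gamma=\log\mathrm{dist}(\cdot,0)+O(1)$. The function $\ell=-\sum_j\gamma\circ s_j\ge0$ is $\Gamma$-invariant, and
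\begin{equation}\label{eq pi}
\|D\pi^{-1}\|\le Ce^{\ell}.
\end{equation}

We call the curves $L_{j,a}=\pi(\{s_j=a\})$, $a\in E$, the \emph{leaves}. They have bounded degree, and only finitely many pass through a given point. For a small fixed $\kappa>0$, the formula
$$v_{j,a}(\pi z)=\kappa\sum_{k\in\Gamma}\gamma(s_j(kz)-a)+u_g(\pi z)-\max u_g$$
defines non-positive $\omega$-psh functions on $\proj^2$. The function $e^{v_{j,a}(x)}$ is continuous in $(a,x)$ and vanishes exactly when $x\in L_{j,a}$. With $\psi=-\sum_jv_{j,0}$, we have
\begin{equation}\label{eq v}
v_{j,a}\circ\pi\le\kappa\,\gamma(s_j-a),\qquad\kappa\,\ell\le\psi\circ\pi\le C(1+\ell).
\end{equation}

\subsection{The maps $f_N$}

\begin{lemma}\label{l h}
There is an endomorphism $h$ of $\proj^2$, of degree $d_0\ge4$, such that $\Crit\,h$ and all the curves $h^{-1}(L_{j,a})$ are hyperbolic.
\end{lemma}

\begin{proof}
Let $q=[x^p:y^p:z^p]$ with $p\ge5$ prime. Let $Z$ be an irreducible curve of degree less than $p$ that avoids the three vertices of the coordinate triangle. Its normalization has at least three points over the triangle. At each of them a ratio of coordinates vanishes to an order prime to $p$. So for any component $Z'$ of $q^{-1}(Z)$, all ramification indices of the map of normalizations over these points are multiples of $p$. As $-2+3(1-1/p)>0$, the Riemann--Hurwitz formula shows that $Z'$ has genus at least two.

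Take $p$ larger than the degrees of the leaves. Then $q^{-1}(L_{j,a})$ is hyperbolic, except perhaps for the finitely many leaves through a vertex. Take a second such map $q'$, with a large exponent, in coordinates whose vertices avoid the preimages under $q$ of these leaves. All leaves have hyperbolic preimages under $q\circ q'$. This property is open, by Brody's lemma and the compactness of $E$.

Finally, a generic endomorphism of degree $d_0$ has a smooth critical curve of degree $3d_0-3$. This follows from transversality, because its $1$-jet at a point can be prescribed and the jets of rank zero have codimension four. We take for $h$ a generic small perturbation of $q\circ q'$.
\end{proof}

Fix $h$, and put $f_N=h\circ g^N$ and $d=d_04^N$. Until the end of Section \ref{s disks}, constants denoted by $C$ do not depend on $N$ unless we say so.

From $g^N(\pi z)=\pi(2^Nz)$ we get $Dg^N(\pi z)^{-1}=2^{-N}D\pi(z)D\pi(2^Nz)^{-1}$. With \eqref{eq Psi v}, \eqref{eq pi} and \eqref{eq v}, this gives
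\begin{equation}\label{eq loss}
\Psi_{f_N}\le-N\log2+C\left(1+\psi\circ g^N+|v_h|\circ g^N\right).
\end{equation}
It also shows that $\Crit\,g^N$ lies in a finite union of leaves. Since $\Crit f_N=\Crit\,g^N\cup g^{-N}(\Crit\,h)$, the curve $f_N^{-1}(\Crit f_N)$ is hyperbolic.

Let $\V_N$ be the open set of endomorphisms $f$ of degree $d$ such that
$$\sup_x\mathrm{dist}(f(x),f_N(x))<1/N,\qquad d\,\|u_f-u_{f_N}\|_\infty<1/N .$$
For $0\le i\le N$ put $S_i=4^{i-N}d_0^{-1}(h\circ g^{N-i})^*T_{f_N}$. The equality $S_0=T_{f_N}$ gives
$\mathrm{osc}(u_{f_N}-u_g)\le4^{-N}(C+\mathrm{osc}(u_{f_N}-u_g))$. Hence
\begin{equation}\label{eq close}
\|u_f-u_g\|_\infty\le C4^{-N}\qquad(f\in\V_N).
\end{equation}
As $N\to\infty$, every sequence of currents $S_i$ thus has a subsequence whose potentials converge uniformly. The limit is $T_g$, or a positive multiple of $(h\circ g^k)^*T_g$ for some $k$. Each of these limits gives positive mass to every non-constant disk.

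For $f\in\V_N$ and any holomorphic disk $\varphi$,
\begin{equation}\label{eq inter}
4^i\varphi^*T_f=(g^i\circ\varphi)^*S_i+\ddc b,\qquad d\,\varphi^*T_f=(f_N\circ\varphi)^*T_{f_N}+\ddc b',
\end{equation}
where $b,b'$ are continuous and $|b|,|b'|\le1/N$.

\subsection{A three-disk inequality}
Put $\theta=2^{-24}$.

\begin{prop}\label{p three}
There is $B$ such that the following holds for all large $N$ and all $f\in\V_N$. Let $\varphi:D\to\proj^2$ be holomorphic on a disk, and assume that $m=\varphi^*T_f$ has mass at most $1/2$. Let $D'\subset\frac12D$ be a disk whose radius is $1/8$ of that of $D$. Then
$$m(\tfrac12D)\le\theta\,m(D)+B\,m(D').$$
\end{prop}

\begin{proof}
Otherwise there is a sequence of counterexamples on $D=\D$ with $B,N\to\infty$. The inequality is homogeneous in $m$. Replacing $\varphi$ by $f^n\circ\varphi$ multiplies $m$ by $d^n$, so we may assume that $1/(2d)<m(\D)\le1/2$. Let $i\le N$ be maximal with $4^im(\D)\le1/2$. Then $\tilde m=4^im$ has mass at least $1/(2d_0)$. So $\tilde m(\frac12\D)\ge\theta/(2d_0)$, while $\tilde m(D')\to0$.

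By \eqref{eq inter} and Lemma \ref{l small}, the maps $g^i\circ\varphi$ form a normal family. Along a subsequence they converge to a disk $\Phi$, the currents $S_i$ converge to a limit $S$ as above, and $\tilde m\to\Phi^*S$. This measure vanishes on the limit of the disks $D'$. Hence $\Phi$ is constant and $\Phi^*S=0$. This contradicts the lower bound on $\tilde m(\frac12\D)$.
\end{proof}

Taking $D'\subset\frac12D\setminus\frac14D$ gives $m(\frac14D)\le\theta m(D)+B\,(m(D)-m(\frac14D))$, that is,
\begin{equation}\label{eq frost}
m(\tfrac14D)\le\varrho\,m(D),\qquad\varrho=\frac{\theta+B}{1+B}<1 .
\end{equation}

\section{Recurrence of disks near hyperbolic curves}\label{s rec}

Let $N$ be large and $f\in\V_N$. Let $\varphi:\Delta\to\proj^2$ be holomorphic on a disk, and assume that $m=\varphi^*T_f$ has mass at most $1/2$. We treat three cases together. Each consists of maps $Y_n$, numbers $\lambda_n$ and a family of non-positive $\omega$-psh functions $v$:
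$$
\begin{array}{llll}
\text{(I)}&Y_n=f^n\circ\varphi,&\lambda_n=d^n,&v=v_{j,a}\ \ (1\le j\le4,\ a\in E);\\[2pt]
\text{(II)}&Y_n=g^N\circ f^n\circ\varphi,&\lambda_n=4^Nd^n,&v=v_h;\\[2pt]
\text{(III)}&Y_n=f^n\circ\varphi,&\lambda_n=d^n,&v=v_f.
\end{array}
$$
In case (III) we restrict $f$ to a smaller neighbourhood of $f_N$, and the constants may depend on $N$. In no case do they depend on $f$, $\varphi$, $n$ or $v$.

Put $m_n=\lambda_nm$. In all three cases $m_n=Y_n^*\omega+\ddc b_n$, with $b_n$ continuous and $|b_n|\le C_0$. By homogeneity, $m_n$ satisfies Proposition \ref{p three} and \eqref{eq frost} on every disk $D\subset\Delta$.

\begin{lemma}\label{l A}
There is $A\ge1$ such that, for $n\ge1$ and every disk $D\subset\Delta$,
$$v\circ Y_n<-A\text{ on }D\quad\Longrightarrow\quad m_n(\tfrac12D)\le A .$$
\end{lemma}

\begin{proof}
Rescale so that $D=\D$, and put $\phi=f^{n-1}\circ\varphi$.

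In case (I), $\exp(v_{j,a}\circ h)$ is as small as we wish along $g^N\circ\phi$, provided $A$ and $N$ are large. By Lemma \ref{l h}, Brody's lemma and the compactness of $E$, the derivative of $g^N\circ\phi$ is uniformly bounded on $\frac34\D$. So is that of $f_N\circ\phi$. The second identity in \eqref{eq inter}, tested on a cut-off function, bounds the mass of $m_n=d\,\phi^*T_f$ on $\frac12\D$.

In case (II), $Y_n$ stays near the hyperbolic curve $\Crit\,h$, so its derivative is bounded on $\frac34\D$. In case (III), $\phi$ stays near the hyperbolic curve $f_N^{-1}(\Crit f_N)$, so its derivative is bounded on $\frac34\D$. In both cases $m_n(\frac12\D)$ is bounded. It remains to increase $A$ beyond these bounds.
\end{proof}

The next lemma is the main estimate. Jensen's formula and Lemma \ref{l A} would give it with exponent $1$, which is not enough. The gain comes from the three-disk inequality.

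\begin{lemma}\label{l key}
There are $C_1,C$ such that, if $n\ge1$, $C_1D\subset\Delta$ and $m_n(D)>1/2$, then
$$\sup_{\frac1{100}D}v\circ Y_n\ge-C\,m_n(C_1D)^{1/8}.$$
\end{lemma}

\begin{proof}
Choose $k$ with $\varrho^{-k}>2A$. Put $C_1=4^{k+1}$ and $K=m_n(C_1D)>1/2$. By \eqref{eq frost}, $m_n(4^kD)>A$. By Lemma \ref{l A}, the open set $\{v\circ Y_n<-A\}$ does not contain $2\cdot4^kD$. We may assume that it contains $\frac1{100}D$. Rescale so that the largest disk concentric with $D$ that it contains is $\D$. Then $2\D\subset C_1D$, the radius of $\frac1{100}D$ is bounded below, and there is $t_0\in\partial\D$ with $v(Y_n(t_0))\ge-A$.

\emph{Step 1: a slightly larger disk has little mass.} For $t\in\partial\D$ put $a_i=m_n(D(t,2^{-i}))$, so that $a_0\le K$. The disk $D'$ of centre $(1-2^{-i-2})t$ and radius $2^{-i-3}$ lies in $D(t,2^{-i-1})$, and $2D'\subset\D$. So $m_n(D')\le A$. Proposition \ref{p three} gives $a_{i+1}\le\theta a_i+AB$, whence
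$$a_i\le\theta^iK+2AB .$$
Let $i\ge2$ be minimal with $\theta^iK\le1$, and put $s=2^{-i}$. Then $1/s\le CK^{1/24}$, and $m_n(D(t,s))\le C$ for all $t\in\partial\D$.

The annulus $\{||t|-1|\le s/2\}$ is covered by $O(1/s)$ such disks. The disk $D(0,1-s/2)$ has a Whitney cover by $O(1/s)$ disks $D''$ with $2D''\subset\D$, and each has mass at most $A$. So $D_s=D(0,1+s/2)$ satisfies $m_n(D_s)\le C/s$.

\emph{Step 2: a maximum principle.} Let $p\ge0$ be the Green potential of $m_n$ in $D_s$, so that $\ddc p=-m_n$. By \eqref{eq frost}, $m_n(D(t_0,4^{-j}s))\le C\varrho^j$ for $j\ge0$. Therefore
$$p(t_0)\le\int_{D_s}\log\frac3{|t-t_0|}\,dm_n(t)\le\frac Cs\log\frac1s\le\frac C{s^2}.$$
The function $w=v\circ Y_n-b_n-C_0-p$ is subharmonic on $D_s$. It satisfies $w\le v\circ Y_n\le0$ and $w(t_0)\ge-C/s^2$. Put $-M=\sup_{\frac1{100}D}w$. Compare $w$ with a function $\alpha\log|t|+\beta$ on the annulus between $\frac1{200}D$ and $\partial D_s$. This gives $w(t_0)\le-Ms/C$. Hence $M\le C/s^3\le CK^{1/8}$.
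\end{proof}

We now sum this estimate over space and time. For a sequence $(a_n)$ that is defined and finite for $n\ge n_1$, write $\Av\,a_n=\limsup_n\frac1n\sum_{i=n_1}^na_i$. For a square $Q$, let $D_Q$ be the concentric disk whose radius is $8$ times the side of $Q$.

Let $Q_0$ be a square with $m(Q_0)>0$ and $4C_1D_{Q_0}\subset\Delta$. Let $\chi\ge0$ be a smooth function supported in its interior. Let $\Q_n$ be the family of maximal dyadic subsquares $Q$ of $Q_0$ with $m_n(D_Q)\le1/2$. By \eqref{eq frost} it is a finite partition of $Q_0$. We only consider $n\ge1$ so large that $Q_0\notin\Q_n$.

\begin{prop}\label{p part}
There are numbers $1\le M_Q\le C\lambda_n^{1/8}$, for $Q\in\Q_n$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item In the affine coordinate in which $Q$ has centre $0$ and side $1$, we have $\|Y_n'\|\le C$ on $D(0,7)$, and $\sup_Qv\circ Y_n\ge-M_Q$ for every $v$ in the family.
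\item $\displaystyle\Av\ \lambda_n^{-1}\sum_{Q\in\Q_n}M_Q^4\,\sup_Q\chi\le CN\int\chi\,dm$.
\item $\displaystyle\Av\int\chi\,(v\circ Y_n)^2\,dm\le CN\int\chi\,dm$.
\end{enumerate}
\end{prop}

\begin{proof}
The bound on $Y_n'$ follows from Lemma \ref{l small}. By maximality, $m_n(3D_Q)>1/2$. Put $\widetilde Q=3C_1D_Q$. Lemma \ref{l key}, applied to $3D_Q$, gives (i) with $M_Q=C\,m_n(\widetilde Q)^{1/8}$.

We have $\lambda_n^{-1}M_Q^4=C\,m(\widetilde Q)\,m_n(\widetilde Q)^{-1/2}$. For a given $Q$, the numbers $m_n(\widetilde Q)$ grow geometrically with $n$, and they exceed $1/2$ when $Q\in\Q_n$. So the total contribution of $Q$ to (ii), over all $n$, is at most $C\,m(\widetilde Q)\sup_Q\chi$.

The disks $\widetilde Q$ of a given generation $k$ have bounded overlap. So this generation contributes at most $C\int\chi\,dm+O(2^{-k})$, where the error depends on $\chi$. By \eqref{eq frost}, $m(\widetilde Q)\le\varrho^{\lfloor k/2\rfloor}$. Hence only generations $k\le Cn\log d\le CnN$ occur up to time $n$. This proves (ii).

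In the coordinate of (i), $v\circ Y_n+C|t|^2$ is subharmonic on $D(0,7)$. By \eqref{eq frost}, $m_n|_Q$ satisfies the hypothesis of Lemma \ref{l sh}(i). So $\int_Q(v\circ Y_n)^2dm_n\le CM_Q^2$, and (iii) follows from (ii).
\end{proof}

\section{Proof of Theorem \ref{th disks}}\label{s disks}

Case (II) controls the last term of \eqref{eq loss}. The term $\psi\circ g^N$ needs another argument, since the poles of $\psi$ are not hyperbolic. We first bound the angle between $Y_n$ and the leaves. We then use the fact that $g^N$ preserves this angle in the flat metric.

We keep the setting of Proposition \ref{p part}, in case (I). By (i), $Y_n$ is not contained in a leaf. Outside a discrete set we can therefore write locally $Y_n=\pi\circ z$. Put
$$\tau_j=\frac{|(s_j\circ z)'|}{|z'|},\qquad\tau=\tau_1\tau_2\tau_3\tau_4,$$
where the norms are the flat ones. The function $\tau$ does not depend on the lift $z$.

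\begin{lemma}\label{l angle}
For $Q\in\Q_n$ we have $\int_Q(\log^+\frac1\tau)^2\,Y_n^*T_g\le CM_Q^4$.
\end{lemma}

\begin{proof}
Use the coordinate of Proposition \ref{p part}(i), and write $M=M_Q$. The function
$$W=\sum_j\log|(s_j\circ z)'|-4\,\ell\circ z$$
does not depend on the lift. By \eqref{eq pi}, $|z'|\le Ce^{\ell\circ z}$ on $D(0,7)$. So $W\le C$ and $\log\tau\ge W-C$ there. Outside the discrete set, $\ddc W\ge-Cz^*\omega_X=-CY_n^*T_g$. Hence $W$ plus a uniformly bounded function extends to a non-positive subharmonic function on $D(0,6)$. Since $u_g$ is H\"older, $Y_n^*T_g$ satisfies the hypothesis of Lemma \ref{l sh}(i) on $Q$. It thus suffices to prove that $\sup_{D(0,2)}W\ge-CM^2$.

By Lemma \ref{l sh}(i) for Lebesgue measure, there is $t_0\in Q$ with $\psi(Y_n(t_0))\le CM$. By \eqref{eq v}, \eqref{eq pi} and the inverse function theorem, there is a lift $z$ on a disk $D(t_0,r)$ of radius $r=e^{-CM}\le1/2$, with $\ell\circ z\le CM$ on this disk.

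Fix $j$ and put $a=s_j(z(t_0))$. By Lemma \ref{l sh}(ii), $v_{j,a}\circ Y_n\ge-CM^2$ at some point of $D(t_0,r/2)$. By \eqref{eq v}, the distance from $s_j\circ z$ to $a$ is at least $e^{-CM^2}$ at that point. So $\log|(s_j\circ z)'|\ge-CM^2$ somewhere in $D(t_0,r/2)$. This function is subharmonic and at most $CM$ on $D(t_0,r)$. Its mean over $D(t_0,r)$ is therefore at least $-CM^2$. Summing over $j$, the mean of $W$ is at least $-CM^2$.
\end{proof}

\begin{lemma}\label{l psi}
$\displaystyle\Av\int\chi\,(\psi\circ g^N\circ Y_n)\,dm\le C\sqrt N\int\chi\,dm$.
\end{lemma}

\begin{proof}
We use repeatedly the following remark. If $S$ is a positive closed $(1,1)$-current with continuous potentials, then $d^{-n}Y_n^*S\to\|S\|\,m$ weakly.

\emph{Step 1: the estimate with $d^{-n}Y_n^*T_g$ in place of $m$.} The function $F=e^{-\gamma}$ is in $L^p(E)$ for $p<2$. So
$$\sum_js_j^*\big(F(2^N\cdot)\,\omega_E\big)$$
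is a $\Gamma$-invariant positive closed current on $X$ with continuous potentials. Its cohomology class does not depend on $N$. It equals $\pi^*\Xi$, where $\Xi$ is a positive closed current on $\proj^2$ with continuous potentials, whose mass does not depend on $N$.

Apply the inequality $y\le e^y$ to $y=-\gamma(2^Ns_j\circ z)+2\log\tau_j$ and sum over $j$. This gives
$$\ell(2^Nz)\le2\log\frac1\tau+\sum_j\tau_j^2\,F(2^Ns_j\circ z).$$
Multiply by $z^*\omega_X=Y_n^*T_g$. Since $\tau_j^2\,z^*\omega_X=(s_j\circ z)^*\omega_E$, we get from \eqref{eq v}
$$(\psi\circ g^N\circ Y_n)\,Y_n^*T_g\le C\Big(1+\log^+\frac1\tau\Big)Y_n^*T_g+C\,Y_n^*\Xi .$$
Lemma \ref{l angle}, Proposition \ref{p part}(ii) and the Cauchy--Schwarz inequality yield
$$\Av\ d^{-n}\int\chi\,(\psi\circ g^N\circ Y_n)\,Y_n^*T_g\le C\sqrt N\int\chi\,dm .$$

\emph{Step 2: changing the measure.} Put $U_n=4^{-N}d^{-n}\psi\circ g^N\circ Y_n$. After an integration by parts, the difference between the integrals against $m$ and against $d^{-n}Y_n^*T_g$ is
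$$e_n=4^N\int\big((u_f-u_g)\circ Y_n\big)\,\ddc(\chi U_n).$$
By \eqref{eq close}, $|e_n|$ is at most $C$ times the total variation of $\ddc(\chi U_n)$.

The function $-\psi$ is $4\omega$-psh. So $\ddc U_n\le4\omega_n$, where $\omega_n=4^{-N}d^{-n}(g^N\circ Y_n)^*\omega$ tends weakly to $m$. Hence $|\ddc U_n|\le8\omega_n-\ddc U_n$.

Next, $\gamma(2^Ns)=\sum_{2^Na=0}\gamma(s-a)$ up to a constant. By \eqref{eq v}, $\psi\circ g^N$ is at most $C_N$ times $1+\sum|v_{j,a}|$, where the sum is finite. Lemma \ref{l sh}(i), applied on each $Q\in\Q_n$ to Lebesgue measure, shows that the mean of $U_n$ over $Q_0$ is at most $C_Nd^{-n}\max_QM_Q$. This tends to $0$. The measures $\ddc U_n$ have locally bounded mass, so $U_n\to0$ in $W^{1,1}_{loc}$ in the interior of $Q_0$.

Thus the terms of $\ddc(\chi U_n)$ that involve derivatives of $\chi$ tend to zero in mass, and $\limsup\int\chi|\ddc U_n|\le8\int\chi\,dm$. So $\limsup|e_n|\le C\int\chi\,dm$.
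\end{proof}

\begin{prop}\label{p mean}
For every large $N$ there are an open neighbourhood $\U$ of $f_N$ and a constant $C_N$ with the following property. Let $f\in\U$, let $\varphi$ be as in Theorem \ref{th disks}, and put $m=\varphi^*T_f$. For every smooth $\chi\ge0$ with compact support in $\D$,
\begin{align*}
\Av\int\chi\,(\Psi_f\circ f^n\circ\varphi)^2\,dm&\le C_N\int\chi\,dm,\\
\Av\int\chi\,(\Psi_f\circ f^n\circ\varphi)\,dm&\le-\left(\tfrac12-\varepsilon\right)\log d\int\chi\,dm .
\end{align*}
\end{prop}

\begin{proof}
All these integrals are finite, since $m$ has H\"older potentials and the singularities are logarithmic. A partition of unity reduces us to the setting of Proposition \ref{p part}; the case $m(Q_0)=0$ is trivial. The first inequality then follows from case (III) and \eqref{eq Psi v}.

By \eqref{eq loss}, Lemma \ref{l psi} and case (II),
$$\Av\int\chi\,(\Psi_{f_N}\circ f^n\circ\varphi)\,dm\le(-N\log2+C\sqrt N)\int\chi\,dm .$$
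The function $\min(\Psi_f,C_N)$ depends continuously on $f$ for the uniform norm. So, after shrinking $\U$, we have $\Psi_f\le\Psi_{f_N}+1+\Psi_f^2/C_N$. Hence the last estimate holds for $\Psi_f$, with an extra term $2\int\chi\,dm$. As $\frac12\log d=N\log2+O(1)$, the second inequality follows for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th disks}]
The function $\Psi_f$ is bounded below. By Fatou's lemma and Proposition \ref{p mean}, the integral against $\chi m$ of the lower limit in the statement is at most $-(\frac12-\varepsilon)\log d\int\chi\,dm$. This holds for every $\chi$, which proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{th main}}\label{s main}

Fix $f\in\U$ and write $\sigma=\sigma_T$, $\Psi=\Psi_f$. Constants may now depend on $f$.

\subsection{Hyperbolic times}
Given $\delta,c>0$, let $H_n$ be the set of $x$ such that $f^n$ has an inverse branch on the ball $B(f^n(x),\delta)$ which sends $f^n(x)$ to $x$ and whose image has diameter at most $e^{-cn}$. The next lemma uses the hyperbolic times of \cite{A,ABV}.

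\begin{lemma}\label{l times}
There are $\delta,c,\zeta>0$ such that, for every Borel set $Z$,
\begin{equation}\label{eq times}
\liminf_{n\to\infty}\frac1n\sum_{i=1}^n\sigma(Z\cap H_i)\ge\zeta\,\sigma(Z).
\end{equation}
Every iterate of $f$ has the same property.
\end{lemma}

\begin{proof}
Put $5c=(\frac12-\varepsilon)\log d$, and choose $\Lambda>0$ with $\Psi\ge-\Lambda$. Let
$$\widetilde\Psi=\Psi+\frac{2\Lambda}c(\Psi-R)^+ .$$
By Proposition \ref{p mean} we can fix $R>0$ so that $\Av\int\chi\,(\widetilde\Psi\circ f^n\circ\varphi)\,dm\le-4c\int\chi\,dm$ for all $\varphi$ and $\chi$.

Consider an orbit $x_i=f^i(x)$ that avoids the critical curve, and put $\Sigma_n=\sum_{i<n}(-\widetilde\Psi(x_i)-3c)$. Call $n\ge1$ a \emph{record} if $\Sigma_n\ge\Sigma_k$ for $0\le k\le n$. The increments of $\Sigma_n$ are at most $\Lambda$, so there are at least $\Sigma_n/\Lambda$ records in $[1,n]$. At a record we have, for $1\le k\le n$,
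$$\sum_{i=n-k}^{n-1}\Psi(x_i)\le-3ck,\qquad\Psi(x_{n-k})\le R+ck/2 .$$
By the inverse function theorem there is $c_0>0$ such that, for non-critical $y$, the local inverse of $f$ at $y$ is defined and $e^{\Psi(y)+c}$-Lipschitz on $B(f(y),c_0e^{-2\Psi^+(y)})$. Take $\delta<\min(\frac12,c_0e^{-2R-c})$. By induction on $k$, the inverse branch of $f^k$ sending $x_n$ to $x_{n-k}$ is defined and $e^{-2ck}$-Lipschitz on $B(x_n,\delta)$. So $x\in H_n$.

With $\zeta=c/\Lambda$ we obtain $\liminf\frac1n\sum_{i\le n}\int\chi\,(1_{H_i}\circ\varphi)\,dm\ge\zeta\int\chi\,dm$. By density this extends to all non-negative $\chi\in L^1(m)$. Hence \eqref{eq times} holds for $T\wedge[L]$, for all but countably many lines $L$. We average over $L$ and use Fatou's lemma.

Finally, let $0\le r<p$, and let $\xi$ be the inverse branch given by $x\in H_n$. Then $\xi\circ f^r$ is an inverse branch of $f^{n-r}$ on a ball about $f^{n-r}(x)$ whose radius depends only on $\delta$ and $p$. This gives the statement for $f^p$.
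\end{proof}

We can already prove (a), by an estimate from \cite{Du1}. Let $\chi\ge0$ be smooth on $\proj^2$, with support disjoint from $J_2$. Since $f^{n*}\omega=d^nT-\ddc(u_f\circ f^n)$,
$$\int\chi\,T\wedge f^{n*}\omega=-\int(u_f\circ f^n)\,\ddc\chi\wedge T=O(1).$$
On $H_n$, the Cauchy estimates give $f^{n*}\omega\ge C^{-1}e^{2cn}\omega$. So $\int_{H_n}\chi\,d\sigma\to0$, and \eqref{eq times} forces $\int\chi\,d\sigma=0$. Hence $J_1=J_2$.

\subsection{Densities}
Cover $\proj^2$ by finitely many balls $V_1,\dots,V_r$ of radius $\delta/3$. Let $K$ be a compact set, and $K_n$ its closed $e^{-cn}$-neighbourhood. On the doubled ball $2V_j$ define
$$\Theta_{n,j}=d^{-n}\sum_\xi\xi^*\omega .$$
The sum is over the inverse branches $\xi$ of $f^n$ on $2V_j$ whose image meets $K$ and has diameter at most $e^{-cn}$. These images are disjoint, and $\xi^*T=d^{-n}T$. Therefore
\begin{equation}\label{eq theta}
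f^n_*(\sigma|_{K\cap H_n})\le\sum_j1_{V_j}\,T\wedge\Theta_{n,j},\qquad T\wedge\Theta_{n,j}\le f^n_*(\sigma|_{K_n}).
\end{equation}
Moreover $\int\Theta_{n,j}\wedge\omega\le d^{-n}\int_{K_n}\omega\wedge f^{n*}\omega\le\sigma(K)+o(1)$.

For large $n$, write each $\xi$ in a chart about its image. Then $\Theta_{n,j}$ is comparable, up to a uniform factor, to a finite sum $\sum_ki\beta_k\wedge\bar\beta_k$, where the $\beta_k$ are holomorphic $1$-forms on $2V_j$. By the mean value inequality, $\Theta_{n,j}\le C(\sigma(K)+o(1))\,\omega$ on $V_j$. Thus, with $C$ independent of $K$,
\begin{equation}\label{eq dens}
f^n_*(\sigma|_{K\cap H_n})\le C(\sigma(K)+o(1))\,\sigma .
\end{equation}

\subsection{Invariant sets}
The forms $\Theta_{n,j}$ may degenerate to rank one. So a density argument does not give ergodicity at once; it gives a foliation. Foliations near $J_1$ also arise in the study of the case $\mu_{eq}\ll\sigma_T$ in \cite{Tap}.

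Say that a holomorphic $1$-form $\beta$ \emph{annihilates} a positive $(1,1)$-current $S$ if $S\wedge i\beta\wedge\bar\beta=0$. By the Cauchy--Schwarz inequality this condition is linear in $\beta$. If $\beta\ne0$, we also say that $S$ is tangent to the singular foliation defined by $\beta$.

\begin{lemma}\label{l fol}
Let $Z$ be a Borel set with $f(Z)\subset Z$ and $0<\sigma(Z)<1$, and put $T'=1_{Z^c}T$. Then $\supp(T')=J_1$. At each point of $J_1\setminus\E$ there is a unique germ of singular holomorphic foliation $\F$ to which $T'$ is tangent. The set $Z_1\supset Z^c$ on which $T$ is tangent to $\F$ is totally invariant up to a null set, and $\sigma(Z_1)<1$.
\end{lemma}

\begin{proof}
We have $f^*T'\le dT'$. So $\supp(T')$ is backward invariant. It is not contained in $\E$, so it contains $J_2=J_1$.

Choose a compact $K\subset Z$ with $\sigma(K)>0$. By \eqref{eq times} and \eqref{eq theta}, there are a ball $V=V_j$ and infinitely many $n$ for which the forms $\beta_k$ above satisfy
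$$\sum_k\int_VT\wedge i\beta_k\wedge\bar\beta_k\ge c_1>0,\qquad\sum_k\|\beta_k\|^2_{L^2(2V)}\le C,$$
$$\sum_k\int_{2V}T'\wedge i\beta_k\wedge\bar\beta_k\le C\sigma(K_n\setminus K)\to0 .$$
Call the three summands $a_k,b_k,e_k$, and choose $\epsilon_n\to0$ with $\sum e_k<\epsilon_n$. Some $k$ with $\beta_k\neq0$ satisfies $a_k\ge\frac{c_1}{2C}b_k+\frac{c_1}{2\epsilon_n}e_k$. Also $a_k\le C'b_k$, by the mean value inequality. Normalize this form in $L^2(2V)$ and pass to a limit. We get a holomorphic form $\beta$ on $2V$ that annihilates $T'$ but not $T$. In particular $2V$ meets $J_1=J_2$.

Let $y\in J_1\setminus\E$. Then $y=f^n(x)$ for some $n$ and some $x\in2V$. Since $f^*T'\le dT'$, the pull-back of $\beta$ by any local inverse branch of $f^n$ annihilates $T'$. Consider the traces of the forms $a\beta$, with $a$ holomorphic, under the finite germ of $f^n$ at $x$. They are holomorphic near $y$, not all zero, and annihilate $T'$. This gives a foliation at $y$.

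Two germs of forms at $y$ that annihilate $T'$ are proportional. Otherwise $T'$ would vanish near $y$ outside a curve, hence everywhere near $y$. So $\F$ is unique. By uniqueness, $f$ maps $\F$ to itself at non-critical points. As $f^*T=dT$, the set $Z_1$ is invariant. It does not have full measure, because $\beta$ does not annihilate $T$.
\end{proof}

\begin{prop}\label{p erg}
If $p\ge1$ and $Z$ is a Borel set with $f^p(Z)\subset Z$, then $\sigma(Z)\in\{0,1\}$.
\end{prop}

\begin{proof}
Since Lemma \ref{l times} we have used only \eqref{eq times}, so we may assume that $p=1$. Suppose that $0<\sigma(Z)<1$. Lemma \ref{l fol} gives a foliation $\F_1$ and an invariant set $Z_1$ with $0<\sigma(Z_1)<1$. Applied to $Z_1$, it gives a foliation $\F_2$ to which $T_2=1_{Z_1^c}T$ is tangent, and shows that $\supp(T_2)=J_1$. By the definition of $Z_1$, the germs of $\F_1$ and $\F_2$ differ at every point of $J_1\setminus\E$.

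Near such a point, and outside a curve, there are local coordinates $(x,y)$ in which
$$T_1:=1_{Z_1}T=a\,i\,dx\wedge d\bar x,\qquad T_2=b\,i\,dy\wedge d\bar y,$$
where $a,b$ are positive measures. The currents $dT_1$ and $dT_2$ involve different monomials, and their sum is zero. So $T_1$ is closed there. It gives no mass to analytic sets, so it is closed on $\proj^2$ by the Skoda--El Mir theorem \cite[III.2]{Dem}.

The potentials of $T_1$ and $T_2$ are upper semicontinuous with a continuous sum, hence continuous. Therefore $T_1=d^{-n}f^{n*}T_1\to\sigma(Z_1)\,T$. This is incompatible with $0<\sigma(Z_1)<1$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of (b)]
Let $\bar\nu$ be a cluster value of $\frac1n\sum_{i=1}^nf^i_*\sigma$. By \eqref{eq times}, and \eqref{eq dens} with $K=\proj^2$, its absolutely continuous part $\nu$ is non-zero. The measure $f_*\nu$ is absolutely continuous and at most $\bar\nu$, hence at most $\nu$. As the masses agree, $\nu$ is invariant. We normalize it to have mass one.

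The set where its density is positive is forward invariant up to a null set. By Proposition \ref{p erg}, $\nu$ is equivalent to $\sigma$ and is ergodic for every iterate of $f$. Uniqueness and the statement on almost every orbit follow.

Let $Z$ be a set of positive measure in the tail $\sigma$-algebra, and write $Z=f^{-n}(Z_n)$. Take a compact $K\subset Z$ with $\sigma(K)>0$. The measure $f^n_*(\sigma|_{K\cap H_n})$ is carried by $Z_n$, and its mass is at least $\zeta\sigma(K)/2$ for infinitely many $n$. By \eqref{eq dens}, $\sigma(Z_n)\ge\zeta/(4C)$ for some $n$. Since $\sigma\ll\nu$, the number $\nu(Z)=\nu(Z_n)$ is bounded below independently of $Z$. So the tail algebra is finite modulo null sets, and some iterate of $f$ fixes its atoms. By Proposition \ref{p erg} it is trivial, that is, $\nu$ is exact. The reverse martingale theorem then gives $\|f^n_*\sigma-\nu\|\to0$.
\end{proof}

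\begin{proof}[Proof of (c)]
Apply Theorem \ref{th disks} to almost every line, and use Birkhoff's theorem. We find that $\Psi\in L^1(\nu)$ and $\chi_2\ge-\int\Psi\,d\nu\ge(\frac12-\varepsilon)\log d$. In particular $\log\mathrm{dist}(\cdot,\Crit f)\in L^1(\nu)$.

Let $\mathcal J$ be the Jacobian of $f$ with respect to $\sigma$. Since $f^{n*}\sigma=d^nT\wedge f^{n*}\omega$, it is bounded above, and
$$\prod_{i<n}\mathcal J\circ f^i\ge d^n\|(Df^n)^{-1}\|^{-2}.$$
So $\int\log\mathcal J\,d\nu\ge\log d+2\chi_2$. The logarithm of the Jacobian with respect to $\nu$ is non-negative and differs from $\log\mathcal J$ by a coboundary, so it has the same integral. By Rokhlin's inequality this integral is at most $h_\nu(f)$.

Conversely, for an ergodic measure with $\log\mathrm{dist}(\cdot,\Crit f)$ integrable and $\chi_1>\chi_2>0$, De Th\'elin's inequality \cite{dT} states that $h_\nu(f)\le\log d+2\chi_2$. If $\chi_1=\chi_2$, the same bound is the average of Ruelle's inequality $h_\nu(f)\le4\chi_2$ and of $h_\nu(f)\le2\log d$.
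\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
The basin of $\nu$ has full measure, and $\nu$ is not of saddle type. By \eqref{eq times}, almost every $x$ lies in $H_n$ for infinitely many $n$. Suppose that $\varphi$ is a Fatou disk with $\varphi(0)=x$. On a small disk about $0$, each $f^n\circ\varphi$ takes its values in $B(f^n(x),\delta)$. The image of this small disk under $\varphi$ then has diameter at most $e^{-cn}$ for infinitely many $n$. So $\varphi$ is constant, a contradiction.
\end{proof}

\section{Further remarks}\label{s rmk}

\subsection{The two invariant measures}
The measure $\mu_{eq}$ is the only measure of entropy $2\log d$ \cite{BD}. By (c), we therefore have $\nu=\mu_{eq}$ exactly when $\chi_2=\frac12\log d$. In all other cases $\mu_{eq}$ and $\sigma_T$ are mutually singular, although they have the same support.

\subsection{Open questions}
Proposition \ref{p three} and Lemma \ref{l A} rest on compactness, so our degrees are large and not explicit.

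\begin{question}
Does Theorem \ref{th main}(b) hold, with two positive exponents, on an open set of maps in every degree $d\ge2$? Does it hold on open sets of endomorphisms of $\proj^k$ for $k\ge3$?
\end{question}

Our maps satisfy $J_1=J_2$. So they do not settle the question of \cite{Da} when it is restricted to points outside $J_2$.

\begin{question}
For a generic endomorphism of $\proj^2$, is $\sigma_T$-almost every point of $J_1\setminus J_2$ in the basin of a saddle measure?
\end{question}

\end{document}
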